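\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\TT{{\mathbb T}}
\def\CA{{\mathcal A}}
\def\fg{{\mathfrak g}}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\e}{\mathrm{e}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Tight designs and cubature on homogeneous spaces]
{Tight designs and minimal cubature on compact homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The sharpness of the Fisher type lower bound for cubature of large degree is
determined on every compact connected homogeneous manifold. The bound is
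asymptotically sharp if and only if the manifold is a torus whose frequency
polytope tiles by translations. In all other cases it is exceeded by a constant
factor, even if weights of arbitrary sign are allowed, so that tight designs
exist in only finitely many degrees. More precise results are given for cubature
of trigonometric degree.
\end{abstract}

\maketitle

\section{Introduction}

A cubature formula that is exact for polynomials of degree $2n$ has at least as
many nodes as there are linearly independent polynomials of degree $n$. This is
the Fisher type bound, and a formula that attains it, or its refinement for odd
degree, is called a tight design. On the circle, equally spaced points give tight
designs of every degree. The question is on which other spaces this happens, at
least asymptotically.

The answer is known for symmetric spaces of rank one. The bound on the sphere is
due to Delsarte, Goethals and Seidel \cite{DGS}. By the theorems of Bannai and
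Damerell \cite{BD} and of Bannai and Hoggar \cite{BH}, tight designs on spheres
and projective spaces of dimension at least two have bounded degree. For positive
weights, asymptotically better bounds on these spaces were found by Yudin
\cite{Y} and Lyubich \cite{Ly}. Yudin's bound is extended in \cite{ES} to designs
on symmetric spaces defined by the eigenvalues of the Laplacian; see also
\cite{S} for recent work on bounds for positive weights.

The proofs in \cite{BD,BH} use the zeros of orthogonal polynomials of one
variable, which are not available in higher rank. The Fisher type bound and tight
designs were studied on Grassmannians in \cite{BBC} and on unitary groups in
\cite{RS}, where the existence of tight designs of higher degree is left open.
On the torus $\TT^d$, the bound for trigonometric degree $m$ is attained if
$d\le2$, if $m\le3$, or if $(d,m)=(3,5)$, and no other case appears to be known
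\cite{CL,CS}. For lattice rules this is a problem on perfect Lee codes, which do
not exist for $d\ge3$ and large radius by a theorem of Golomb and Welch
\cite{GW}. A general formula, however, does not come from a code.

The purpose of this paper is to answer the question on all compact connected
homogeneous manifolds, with the degree defined by an arbitrary equivariant
embedding. We prove (Theorem \ref{thm:main}) that the bound is asymptotically
sharp exactly when the manifold is a torus and the convex hull of the
frequencies of degree one tiles by translations. In every other case, each
formula of large degree exceeds the bound by a fixed factor greater than one.
This applies to Grassmannians, flag manifolds and nonabelian compact groups, and
to trigonometric degree on $\TT^d$ for $d\ge3$. No assumption is made on the signs
of the weights, whereas positivity is essential for the linear programming method.

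The proof has three steps. A rescaled reproducing kernel converges to the Fourier
transform of a convex body. A rank argument then turns a nearly minimal formula
into an orthogonal basis of exponentials on this body, which must be a tiling
polytope by the theorem of Lev and Matolcsi \cite{LM} on Fuglede's conjecture.
Finally, a commutator estimate for the $(C,1)$ means shows that the body can be a
polytope only if the group is abelian. The constants come from compactness and
are not explicit. The case of fixed degree and growing dimension, as in the
conjecture of \cite{IMEG}, is a different problem and is not considered.

Section 2 contains the definitions and the results that we quote. The kernels and
their limits are studied in Section 3, and the main theorem is proved in
Section 4. In Section 5 we show that the bound for trigonometric degree is not
attained if $d\ge3$ and $m\ge C\sqrt d$, nor if $d=3$ and $m\ge6$.

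\section{Polynomials and cubature on homogeneous spaces}

Let $G$ be a compact connected Lie group, with Lie algebra $\fg$, that acts
transitively and effectively on a manifold $M$ of dimension $d\ge1$. Fix $o\in M$
and let $H$ be its stabilizer. We give $M$ an invariant Riemannian metric of total
volume one, with distance $\rho$, and regard the elements of $\fg$ as vector
fields on $M$.

Let $V_1$ be a finite dimensional $G$-invariant space of real continuous
functions that contains the constants and separates points. The space $V_n$ of
{\it polynomials of degree $n$} is spanned by the products of $n$ elements of
$V_1$, and $V_0=\RR$. Let $D_n:=\dim V_n$, let $P_n$ be the orthogonal projection
of $L^2(M)$ onto $V_n$, and let $K_n(x,y)$ be its kernel. By invariance,
\begin{equation}\label{diag}
 |K_n(x,y)|\le K_n(x,x)=\int_M K_n(x,z)^2\,dz=D_n .
\end{equation}
An orthonormal basis of $V_1$, divided by $\sqrt{D_1}$, defines a map $\Phi$ of
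$M$ into a unit sphere. This map is injective and equivariant, hence a smooth
embedding. Its image is an orbit of a compact linear group, hence a real algebraic
set of dimension $d$, and $D_n$ is the Hilbert function of this set. Thus, for some
$\kappa>0$,
\begin{equation}\label{hilbert}
 D_n=\kappa n^d+O(n^{d-1}),\qquad D_n-D_{n-1}=O(n^{d-1}).
\end{equation}

A {\it cubature formula of degree $m$} consists of a finite set $\Xi\subset M$ of
nodes and of weights $w_x$ such that
$$
 \int_M f(x)\,dx=\sum_{x\in\Xi}w_xf(x),\qquad f\in V_m .
$$
Complex weights can be replaced by their real parts, so we assume that the
weights are real and nonzero. Let $N(m)$ be the least number of nodes of such a
formula. The Fisher type bound is
\begin{equation}\label{fisher}
 N(m)\ge D_{\lfloor m/2\rfloor};
\end{equation}
see \cite{HP} for background. In fact, a formula of degree $2n$ has at least $D_n$
positive weights. Otherwise some nonzero $f\in V_n$ vanishes at all nodes of
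positive weight, and the formula gives $\int f^2\le0$.

The usual designs are of this form. On a Grassmannian, $V_1$ is spanned by the
real and imaginary parts of the entries of the projection matrix. For unitary
designs, $M=PU(k)$ and $V_1$ is spanned by those of $U\otimes\overline U$. If $G$
is abelian, then $M=G=\TT^d=\RR^d/\ZZ^d$ and $V_1$ consists of the real
trigonometric polynomials with frequencies in a finite symmetric set that
contains $0$ and generates $\ZZ^d$. We call the convex hull $\Pi$ of this set the
{\it frequency polytope}. The frequencies of $V_n$ lie in $n\Pi$, and
$\kappa=|\Pi|$ by Khovanskii's theorem on sumsets \cite{Kh}. Here $|\cdot|$ denotes
volume.

A bounded set $\Omega\subset\RR^d$ of positive measure is {\it spectral}, with
spectrum $\Lambda$, if $\{\e^{2\pi i\lambda\cdot\xi}:\lambda\in\Lambda\}$ is an
orthogonal basis of $L^2(\Omega)$. An equivalent condition (see
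\cite[Section 2]{LM}) is
\begin{equation}\label{parseval}
 \sum_{\lambda\in\Lambda}\big|\wh{1_\Omega}(v-\lambda)\big|^2=|\Omega|^2
 \qquad\hbox{for almost all $v\in\RR^d$}.
\end{equation}

\begin{thm}\label{thm:LM}\cite[Theorem 1.1]{LM}.
A spectral convex body in $\RR^d$ is a polytope, and it tiles $\RR^d$ by
translations along a lattice.
\end{thm}

We also use the theorem of Venkov and McMullen \cite{Mc} that a convex body which
tiles by translations has centrally symmetric facets and admits a lattice tiling.
The letter $c$ denotes positive constants, not always the same, which in
Sections 3 and 4 depend only on $G$, $M$ and $V_1$.

\section{Reproducing kernels}

\subsection{Localization}
For $X\in\fg$, the operator $X$ is skew-symmetric on $V_n$, and its eigenvalues
there are sums of $n$ eigenvalues on $V_1$. In particular, if $f\in V_n$, then
$s\mapsto f(\exp(sX)x)$ has exponential type at most $cn|X|$. Together with
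Bernstein's inequality on the line, this gives
\begin{equation}\label{bernstein}
 \|Xf\|_p\le cn|X|\,\|f\|_p,\qquad f\in V_n,\quad p=2,\infty .
\end{equation}
Since $Xf\in V_n$, the inequality can be iterated. If the points $y_j$ have mutual
distances at least $1/n$, then Sobolev's inequality on disjoint balls of radius
$c/n$ about them shows that
\begin{equation}\label{MZ}
 \sum_j f(y_j)^2\le cn^d\sum_{r=0}^d n^{-2r}\|\nabla^rf\|_2^2
 \le cn^d\|f\|_2^2,\qquad f\in V_n .
\end{equation}

Let $\theta=\arccos\la\Phi(x),\Phi(y)\ra$, which is comparable to $\rho(x,y)$. For
$m\ge1$ and $l=\lfloor m/(2d)\rfloor$ we define a kernel of Jackson type,
$$
 J_m(x,y):=\left(\frac{\sin (l+\frac12)\theta}{(2l+1)\sin\frac\theta2}\right)^{2d}.
$$
It is a polynomial of degree at most $m$ in $\cos\theta$, so it belongs to $V_m$
in each variable. Moreover, $0\le J_m\le1=J_m(x,x)$, we have $J_m(x,y)\ge\frac12$
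when $m\rho(x,y)$ is small enough, and
\begin{equation}\label{jackson}
 J_m(x,y)\le\frac{c}{(1+m\rho(x,y))^{2d}},\qquad
 \int_M J_m(x,y)\,dy\le cm^{-d}.
\end{equation}

\begin{lem}\label{lem:tail}
For $x\in M$ and $L,n\ge1$,
$$
 \int_{\rho(x,y)\ge L/n}K_n(x,y)^2\,dy\le c\left(L^{-1}+n^{-1}\right)^{1/2}D_n .
$$
\end{lem}

\begin{proof}
Choose $c_0$ such that $J_m\le\frac12$ whenever $m\rho\ge c_0$. By \eqref{diag} we
may assume that $L\ge c_0$. Let $m=\lceil c_0n/L\rceil\le n$. The function
$K_{n-m}(x,\cdot)J_m(x,\cdot)$ belongs to $V_n$, so its inner product with
$K_n(x,\cdot)$ is its value $D_{n-m}$ at $x$. Hence
\begin{align*}
 \int_M K_n^2(1-J_m)\,dy&=D_n-D_{n-m}-\int_M K_n(K_n-K_{n-m})J_m\,dy\\
 &\le2\sqrt{D_n(D_n-D_{n-m})}\le c\sqrt{m/n}\,D_n
\end{align*}
by the Cauchy--Schwarz inequality and \eqref{hilbert}. Since $1-J_m\ge\frac12$
where $\rho\ge L/n$, the lemma follows.
\end{proof}

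\subsection{The scaling limit}
We identify $T_oM$ and its dual with $\RR^d$ and write $\Exp$ for the Riemannian
exponential map at $o$. As in the study of universality limits in one variable
\cite{Lu}, we obtain a limit of the kernels by compactness and identify it from
the reproducing property.

\begin{prop}\label{prop:limit}
Every sequence $n\to\infty$ has a subsequence for which there is a bounded open
convex set $\Omega\subset\RR^d$, symmetric, $H$-invariant and of volume $\kappa$,
such that for every rational $t>0$,
\begin{equation}\label{limit}
 n^{-d}K_{\lfloor tn\rfloor}\left(\Exp\tfrac un,\Exp\tfrac vn\right)
 \longrightarrow\int_{t\Omega}\e^{2\pi i\xi\cdot(u-v)}\,d\xi
\end{equation}
locally uniformly in $(u,v)$, together with all derivatives.
\end{prop}

\begin{proof}
By \eqref{diag} and \eqref{bernstein}, each derivative of the left hand side is
locally bounded, uniformly in $n$. A diagonal argument gives a subsequence along
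which it converges for every rational $t$. Given $w\in T_oM$, choose $X\in\fg$
with $X(o)=w$. In the coordinates $v\mapsto\Exp(v/n)$, the isometry $\exp(X/n)$
converges to the translation by $w$. The limit therefore has the form $k_t(u-v)$.
The function $k_t$ is even and $H$-invariant, $k_t(0)=\kappa t^d$, and
$k_t\in L^2(\RR^d)$ by \eqref{diag} and Fatou's lemma.

Let $f_t=n^{-d}K_{\lfloor tn\rfloor}(o,\cdot)$. These functions are bounded
uniformly in $n$, and
$$
 P_{\lfloor tn\rfloor}f_t=f_t,\qquad P_{\lfloor (s+t)n\rfloor}(f_sf_t)=f_sf_t .
$$
Write the two projections as integrals and evaluate them at $\Exp(u/n)$. By
Lemma \ref{lem:tail} and the Cauchy--Schwarz inequality, the part of each integral
over $\rho(o,y)\ge L/n$ is $O((L^{-1}+n^{-1})^{1/4})$. Letting $n\to\infty$ and
then $L\to\infty$, we obtain
$$
 k_t*k_t=k_t,\qquad k_{s+t}*(k_sk_t)=k_sk_t .
$$
By the first identity, $\wh{k_t}$ is the indicator function of a set $\Omega_t$,
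whose measure is $k_t(0)=\kappa t^d$. By the second,
\begin{equation}\label{support}
 1_{\Omega_s}*1_{\Omega_t}=0\quad\hbox{almost everywhere outside $\Omega_{s+t}$}.
\end{equation}

Let $E$ be the set of density points of $\Omega_t$ and let
$U=\{1_{\Omega_t}*1_{\Omega_t}>0\}$. Then $U$ is open and
$U\supset E+E\supset2E$, whereas $|U|\le|\Omega_{2t}|=|2E|$ by \eqref{support}.
Thus we may take $\Omega_t=\frac12U$. This set is open, hence contained in $E$,
so that $\Omega_t+\Omega_t\subset U=2\Omega_t$. An open set that contains the
midpoints of its pairs of points is convex, and an open convex set of finite
volume is bounded. Now \eqref{support} gives
$\Omega_s+\Omega_t\subset\Omega_{s+t}$. Hence $j\Omega_t\subset\Omega_{jt}$ for
positive integers $j$, and equality holds because the volumes agree.
Consequently $\Omega_t=t\Omega_1$ for rational $t$.
\end{proof}

We call any such $\Omega$ a {\it limit body}. On the torus with its standard
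metric, the left hand side of \eqref{limit} is a Riemann sum up to $o(1)$, and
$\Omega$ is the interior of $\Pi$.

\subsection{Polyhedral limits}
Fix a limit body and the corresponding subsequence. Since $\Omega$ is
$H$-invariant, the action of $G$ carries it to a body in each cotangent space,
which is the unit ball of a norm $\|\xi\|$. This norm is a locally Lipschitz
function on $T^*M$. Let $\Gamma=\{(x,\xi)\in T^*M:\|\xi\|<1\}$, with the
Liouville measure $dx\,d\xi$.

For a vector field $Y$ put $\sigma_Y(x,\xi)=\xi(Y(x))$. The Poisson bracket
satisfies $\{\sigma_Y,f\}=Yf$ for functions $f$ on $M$, and
$\{\sigma_Y,\sigma_{Y'}\}=\sigma_{[Y,Y']}$. We call $Y$ a polynomial field if
$Y=\sum f_jX_j$ with polynomials $f_j$ and $X_j\in\fg$.

\begin{lem}\label{lem:bracket}
If $Y$ is a polynomial field and $\sigma_Y\le\|\xi\|$ on $T^*M$, then there is a
constant $C_Y$ such that
$$
 \{\sigma_Y,\|\xi\|\}^2\le C_Y\left(\|\xi\|-\sigma_Y\right)
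 \qquad\hbox{almost everywhere on $\Gamma$}.
$$
\end{lem}

\begin{proof}
In this proof all spaces are complexified. Let $L_X=X/(2\pi in)$ for $X\in\fg$.
Let $\CA$ be the algebra of noncommutative polynomials, with coefficients
independent of $n$, in the $L_X$ and the multiplications by elements of $V_1$.
The symbol $\sigma_A$ of $A\in\CA$ is obtained by replacing $L_X$ with
$\sigma_X$. The following two facts are checked on the generators.
\begin{enumerate}
\item There is a $b=b(A)$ such that $A$ and its formal adjoint map each $V_m$
into $V_{m+b}$. The norm of $A$ on $V_n$ is bounded in $n$, by \eqref{bernstein}.
\item If $A,A'\in\CA$, then $2\pi in[A,A']$ belongs to $\CA$ and has symbol
$\{\sigma_A,\sigma_{A'}\}$.
\end{enumerate}
Write $A_n=P_nAP_n$, regarded as an operator on $V_n$. By (1), the difference
$A_nA'_n-(AA')_n$ is bounded and vanishes on $V_{n-b(A')}$. Its rank is therefore
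$O(n^{d-1})$.

The trace of $AP_m$ is the integral over the diagonal of $A$ applied to $K_m$ in
the first variable. By \eqref{limit} and invariance, $n^{-d}\tr(AP_{\lfloor tn\rfloor})$
tends to the integral of $\sigma_A$ over $\{\|\xi\|<t\}$ for rational $t\le1$.
By (1) and \eqref{hilbert}, this extends to all $t\in[0,1]$, uniformly. Now let
$$
 Z:=P_0+P_1+\cdots+P_{n-1},
$$
so that $Z/n$ is the operator of $(C,1)$ means and $Z=n-m$ on $V_m\ominus V_{m-1}$
for $m\le n$. Summation by parts gives
\begin{equation}\label{trace}
 n^{-d}\tr\big((Z/n)^jA_n\big)\longrightarrow\int_\Gamma(1-\|\xi\|)^j\sigma_A,
 \qquad j=0,1,2,\ldots.
\end{equation}

The operator $B=\frac12\sum(f_jL_{X_j}+L_{X_j}f_j)$ is symmetric and has symbol
$\sigma_Y$. With respect to the spaces $V_m\ominus V_{m-1}$, the operator $B_n$
has a bounded number of nonzero block diagonals. Each of them has norm at most
$\|B_n\|$, and the commutator with $Z$ multiplies it by a bounded integer. Hence
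$[Z,B_n]$ and $[Z,[Z,B_n]]$ are bounded in norm by a constant $C$ that depends
only on $Y$. Let
$$
 T:=I-Z/n-B_n\qquad\hbox{on $V_n$}.
$$
These operators are self-adjoint and uniformly bounded. Since
$[Z/n,B_n]=O(1/n)$, it follows from \eqref{trace} that
$n^{-d}\tr T^j\to\int_\Gamma(\|\xi\|-\sigma_Y)^j$ for every $j$. By the
Weierstrass theorem and the hypothesis on $Y$, the negative part of $T$ satisfies
$\tr T_-=o(n^d)$.

Let $A=A_0^*A_0$ with $A_0\in\CA$, let $a=|\sigma_{A_0}|^2$ be its symbol, and
define
$$
 F(s):=n^{-d}\tr\big(A_n\e^{isZ}T\e^{-isZ}\big),\qquad s\in\RR .
$$
Since $A_n$ is nonnegative and bounded, we have, uniformly in $s$,
$$
 F(s)\ge-o(1),\qquad |F''(s)|\le C\int_\Gamma a+o(1),\qquad
 F(0)\to\int_\Gamma a\,(\|\xi\|-\sigma_Y).
$$
Furthermore, $F'(0)=-in^{-d}\tr(Z[B_n,A_n])$. The difference $[B_n,A_n]-[B,A]_n$
is bounded and vanishes on $V_{n-b}$ for a fixed $b$, and $0\le Z\le b$ on
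$V_n\ominus V_{n-b}$. Its product with $Z$ thus has trace $O(n^{d-1})$. By (2) and
\eqref{trace},
$$
 F'(0)\to-\frac1{2\pi}\int_\Gamma(1-\|\xi\|)\{\sigma_Y,a\}
 =-\frac1{2\pi}\int_\Gamma a\,\{\sigma_Y,\|\xi\|\}.
$$
The integration by parts is valid because Hamiltonian flows preserve the Liouville
measure and $(1-\|\xi\|)_+$ is a Lipschitz function of compact support. Taylor's
formula now gives
$$
 \int_\Gamma a\left(\|\xi\|-\sigma_Y-\frac s{2\pi}\{\sigma_Y,\|\xi\|\}
 +\frac C2s^2\right)\ge0,\qquad s\in\RR .
$$
By the Stone--Weierstrass theorem, the functions $a$ approximate every nonnegative
continuous function on $\overline\Gamma$. Hence, almost everywhere, the expression
in parentheses is nonnegative for all rational $s$. Its discriminant is then
nonpositive, which is the assertion.
\end{proof}

\begin{prop}\label{prop:abelian}
If the closure of a limit body is a polytope, then $G$ is abelian.
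\end{prop}

\begin{proof}
An isometry that fixes $o$ is determined by its differential, so $H$ acts
faithfully on $T_o^*M$. It permutes the vertices of the polytope and is therefore
finite. Thus $G\to M$ is a covering, and we identify a neighborhood of $o$ with a
neighborhood of the identity in $G$. Write
$$
 \overline\Omega=\{\xi\in\fg^*:\xi(U_j)\le1\hbox{ for all }j\},
$$
with one $U_j\in\fg$ for each facet, and extend each $U_j$ to a left invariant
vector field. Near $o$ we then have $\|\xi\|=\max_j\sigma_{U_j}$.

Let $\zeta$ be a vertex, and let $i$ and $j$ index two facets that contain it. The
vector fields of the action span the tangent spaces, and $V_1$ contains functions
with any prescribed value and differential at $o$. Hence some polynomial field
$Y_0$ agrees with $U_i$ to first order at $o$. It satisfies
$\sigma_{Y_0}\le(1+C\rho(x,o)^2)\|\xi\|$ on $T^*M$ for some $C$. For a large
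integer $l$, the polynomial field
$$
 Y(x)=\left(\frac{1+\la\Phi(x),\Phi(o)\ra}{2}\right)^{l}Y_0(x)
$$
satisfies $\sigma_Y\le\|\xi\|$, since the first factor lies between $0$ and
$\e^{-cl\rho(x,o)^2}$. It still agrees with $U_i$ to first order at $o$.

Let $\xi\in\Omega$ lie in the interior of the cone over the $j$-th facet. Near
$(o,\xi)$ the norm equals the smooth function $\sigma_{U_j}$, so the inequality of
Lemma \ref{lem:bracket} holds at this point by continuity. It reads
$$
 \xi([U_i,U_j])^2\le C_Y\big(\xi(U_j)-\xi(U_i)\big).
$$
Letting $\xi\to\zeta$ gives $\zeta([U_i,U_j])=0$. The normals of the facets through
a vertex span $\fg$, so $\zeta$ vanishes on $[\fg,\fg]$. The vertices span $\fg^*$,
so $[\fg,\fg]=0$.
\end{proof}

\section{Asymptotically minimal cubature}

\subsection{Nearly orthogonal nodes}
It is classical that $K_n(x,y)=0$ for distinct nodes of a formula of degree $2n$
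with $D_n$ nodes. We need a stable version of this fact. Since the weights may be
negative and arbitrarily large, it is obtained from ranks rather than from norms.

\begin{prop}\label{prop:orth}
Let $\Xi$ be the set of nodes of a formula of degree $2n$, let $N=\#\Xi$, and put
$\eta=\max\{N/D_n-1,\,1/n\}^{1/(d+3)}$. There is a set $\Xi'\subset\Xi$ with
$\#\Xi'\ge(1-c\eta)D_n$ such that
$$
 |K_n(x,y)|\le\eta D_n\qquad\hbox{for all distinct $x,y\in\Xi'$}.
$$
\end{prop}

\begin{proof}
We may assume that $\eta$ is small. Let $E$ be the $N\times D_n$ matrix of the
values of an orthonormal basis of $V_n$ at the nodes, and let $W$ be the diagonal
matrix of the weights. Then $E^{\mathsf T}WE=I$, so that
$(EE^{\mathsf T}-W^{-1})WE=0$ and
\begin{equation}\label{lowrank}
 \rank(EE^{\mathsf T}-W^{-1})\le N-D_n\le\eta^{d+3}D_n .
\end{equation}
The entries of this matrix off the diagonal are the numbers $K_n(x,y)$.

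Choose a maximal family of pairs of nodes $(x_i,y_i)$, $1\le i\le s$, such that
the $2s$ nodes are distinct, the $y_i$ have mutual distances at least $1/n$, and
$|K_n(x_i,y_i)|>\eta D_n$. Let $S$ be the set of these $2s$ nodes, and let $\Xi'$
consist of the nodes at distance at least $1/n$ from every point of $S$. By
maximality, $\Xi'$ satisfies the stated inequality. It remains to count its
elements.

Let $R=[\pm K_n(x_i,y_j)]_{i,j=1}^s$, where the sign of each row is chosen to make
the diagonal positive. Up to these signs, $R$ is a submatrix of the matrix in
\eqref{lowrank}. By \eqref{MZ} and \eqref{diag}, the sum of the squares in each row
is at most $cD_n^2$. The elementary inequality
$(\tr R)^2\le\rank R\cdot\tr(RR^{\mathsf T})$ gives
$(s\eta D_n)^2\le\eta^{d+3}D_n\cdot csD_n^2$, that is,
\begin{equation}\label{few}
 s\le c\eta^{d+1}D_n .
\end{equation}

We must still exclude that many nodes cluster near $S$. Let
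$l=\lfloor\eta n\rfloor\ge\eta n/2$ and
$$
 q:=2\sum_{z\in S}J_{2l}(\cdot,z)\in V_{2l}.
$$
As $\eta$ is small, $q\ge1$ on $\Xi\setminus\Xi'$. Let $V'$ be the space of those
$f\in V_{n-l}$ that vanish on $\Xi'$ and at the nodes of negative weight. For
$f\in V'$ the formula applies to $(q-1)f^2$, and all of its terms are nonnegative.
Hence $\int f^2\le\int qf^2$. We sum this over an orthonormal basis of $V'$, whose
squares add up to at most $D_n$ at every point. By \eqref{jackson} and \eqref{few},
$$
 \dim V'\le D_n\int_Mq\le cD_n\,s\,l^{-d}\le c\eta D_n .
$$
On the other hand, at most $N-D_n$ weights are negative, so that
$$
 \dim V'\ge D_{n-l}-\#\Xi'-(N-D_n)\ge(1-c\eta)D_n-\#\Xi'.
$$
The two estimates together complete the proof.
\end{proof}

\begin{prop}\label{prop:spectral}
If $\liminf_{n\to\infty}N(2n)/D_n=1$, then some limit body is spectral.
\end{prop}

\begin{proof}
Choose a sequence along which $N(2n)/D_n\to1$ and \eqref{limit} holds, and write
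$k=\wh{1_\Omega}$. Let $\Xi_n'$ be given by Proposition \ref{prop:orth} for a
formula with $N(2n)$ nodes; here $\eta\to0$. By \eqref{bernstein}, the points of
$\Xi_n'$ have mutual distances at least $c/n$ for large $n$.

Let $B_L$ be the closed ball of radius $L$ about $0$ in $\RR^d$. Averaging over
$G$, we find a translate of $\Xi_n'$ that has at least $(1-o(1))\kappa|B_L|$ points
within distance $L/n$ of $o$. We write these points in the coordinates
$v\mapsto\Exp(v/n)$ and pass to a convergent subsequence. This produces a finite
set $\Lambda_L\subset B_L$ such that
$$
 \#\Lambda_L\ge\kappa|B_L|,\qquad
 k(\lambda-\lambda')=0\quad\hbox{for distinct $\lambda,\lambda'\in\Lambda_L$}.
$$
The sets $\Lambda_L$ are separated uniformly in $L$, and the corresponding
exponentials are orthogonal on $\Omega$. Let $g=k^2/\kappa^2$, so that
$\int g=1/\kappa$. By Bessel's inequality,
$g_L:=\sum_{\lambda\in\Lambda_L}g(\cdot-\lambda)\le1$, and
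$$
 \int_{B_{L+\sqrt L}}(1-g_L)\le|B_{L+\sqrt L}|-\kappa|B_L|\int_{B_{\sqrt L}}g
 =o(|B_L|),\qquad L\to\infty .
$$
Given $j$, averaging over the centers in $B_L$ shows that, for large $L$, there is
a ball of radius $j$ over which the integral of $1-g_L$ is at most $1/j$. Translate
$\Lambda_L$ so that this ball is $B_j$. A subsequence of the translated sets
converges locally, as $j\to\infty$, to a separated set $\Lambda$. Since $g$ is
integrable and the sets are uniformly separated, their distant points contribute
uniformly little to the integral over any fixed ball. Hence
$\sum_{\lambda\in\Lambda}g(\cdot-\lambda)=1$ almost everywhere, which is
\eqref{parseval}.
\end{proof}

\subsection{The classification}
We are now ready for the main result.

\begin{thm}\label{thm:main}
The following statements are equivalent.
\begin{enumerate}
\item $\liminf_{n\to\infty}N(2n)/D_n=1$.
\item $\lim_{m\to\infty}N(m)/D_{\lfloor m/2\rfloor}=1$.
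\item $G$ is abelian, so that $M=\TT^d$, and the frequency polytope tiles $\RR^d$
by translations.
\end{enumerate}
If they fail, then there are $\delta>0$ and $m_0$ such that every cubature formula
of degree $m\ge m_0$, with arbitrary real or complex weights, has at least
$(1+\delta)D_{\lfloor m/2\rfloor}$ nodes.
\end{thm}

\begin{proof}
Assume (1). By Proposition \ref{prop:spectral} and Theorem \ref{thm:LM}, the
closure of some limit body is a polytope that tiles by translations. By
Proposition \ref{prop:abelian}, $G$ is abelian, and this polytope is then $\Pi$.
Thus (3) holds.

Assume (3). Then $\Pi$ tiles along a lattice $A\ZZ^d$. We have $|\det A|=|\Pi|$,
and no nonzero point of this lattice lies in the interior of $2\Pi$. Fix
$\varepsilon>0$, and let $A'$ be the integer matrix obtained by rounding the
entries of $(1+\varepsilon)nA$. Since $A'=(1+\varepsilon)n(I+O(1/n))A$, the lattice
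$A'\ZZ^d$ meets $2n\Pi$ only at $0$ when $n$ is large. Its dual lattice has
$|\det A'|$ points modulo $\ZZ^d$, and the mean of $\e^{2\pi ik\cdot x}$ over these
points is zero for $k\in\ZZ^d\setminus A'\ZZ^d$. They are therefore the nodes of a
formula of degree $2n$, and
$$
 N(2n)\le|\det A'|=\big((1+\varepsilon)^d+o(1)\big)D_n .
$$
Since $N(2n)\le N(2n+1)\le N(2n+2)$, statement (2) follows from \eqref{fisher} and
\eqref{hilbert}. Clearly (2) implies (1). The last assertion follows from the
failure of (1) and $N(2n+1)\ge N(2n)$.
\end{proof}

The refinements of \eqref{fisher} that define tight designs of odd degree in
\cite{BBC,CS,DGS,RS} change only its lower order terms. Hence we have the following
consequence.

\begin{cor}
If $G$ is nonabelian, then tight designs on $M$ exist in only finitely many
degrees. In particular, this holds on every real or complex Grassmannian of
dimension at least two.
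\end{cor}

\section{Cubature on the torus}

For the usual trigonometric degree, $\Pi$ is the cross-polytope. For the projective
toric designs of \cite{IMEG}, it is the convex hull of the roots of type $A_d$.
When $d=2$ these are a square and a hexagon, and explicit formulas can be found in
\cite{CS} and \cite{LSX}, respectively. When $d\ge3$ each of them has a facet that
is a simplex of dimension at least two, so neither tiles. By
Theorem \ref{thm:main}, in both cases \eqref{fisher} is asymptotically sharp if and
only if $d\le2$.

We now consider exact equality for trigonometric degree $m$. In this section
$|k|=|k_1|+\cdots+|k_d|$ for $k\in\ZZ^d$, $Q_R=\{k\in\ZZ^d:|k|\le R\}$ and
$n=\lfloor m/2\rfloor$. Let $\Delta=Q_n$ if $m$ is even and
$\Delta=Q_n\cup(Q_n+(1,0,\ldots,0))$ if $m$ is odd. Since $\Delta$ has diameter $m$,
the matrix $E=[\e^{2\pi ik\cdot x}]_{x\in\Xi,\,k\in\Delta}$ of any formula of degree
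$m$ satisfies $E^*WE=I$. This gives the known lower bound (see \cite{CL,CS})
\begin{equation}\label{moller}
 N(m)\ge\#\Delta .
\end{equation}

Suppose that a formula has $N=\#\Delta$ nodes. Then $W^{-1}=EE^*$, so all weights
equal $1/N$. Define
$$
 \psi(k):=\bigg|\frac1N\sum_{x\in\Xi}\e^{2\pi ik\cdot x}\bigg|^2,\qquad k\in\ZZ^d .
$$
Thus $\psi(0)=1$ and $\psi(k)=0$ for $0<|k|\le m$. This function is a discrete form
of the weak tiling of \cite{LM}, and it takes the place of a perfect code. Write
$q\prec y$ if $q_iy_i\ge0$ and $|q_i|\le|y_i|$ for all $i$.

\begin{lem}\label{lem:psi}
(1) For a finite set $S\subset\ZZ^d$, the matrix $[\psi(k-l)]_{k,l\in S}$ is
positive semidefinite, and the sum of its entries is at least $(\#S)^2/N$.

(2) Let $r=m+1-n$. For every $q\in\ZZ^d$ with $|q|=r$,
$$
 \sum_{|y|=m+1,\ q\prec y}\psi(y)=1 .
$$
\end{lem}

\begin{proof}
The exponentials with frequencies in $S$ are unit vectors in $L^2(\Xi)$, taken with
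the uniform probability measure. Their Gram matrix has trace $\#S$ and rank at most
$N$, and the numbers $\psi(k-l)$ are the squared moduli of its entries. Part (1)
follows from Schur's product theorem and the Cauchy--Schwarz inequality for the
eigenvalues.

Let $\Delta'$ be the image of $\Delta$ under a translation and a signed permutation
of the coordinates. Its exponentials form an orthonormal basis of $L^2(\Xi)$, and
Parseval's identity for the constant function gives $\sum_{\Delta'}\psi=1$. For even
$m$ take $\Delta'=q+Q_n$. For odd $m$ take $\Delta'=(q+Q_n)\cup(q'+Q_n)$, where
$|q-q'|=1$ and $|q'|=r-1$. In both cases $0<|y|\le m+1$ on $\Delta'$, and the points
of $\Delta'$ with $|y|=m+1$ are exactly those in the sum in (2).
\end{proof}

The proof of the next theorem adapts the Elias bound, which was applied to perfect
Lee codes by Lepist\"o \cite{Le}.

\begin{thm}
There is an absolute constant $C$ such that the inequality \eqref{moller} is strict
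whenever $d\ge3$ and $m\ge C\sqrt d$.
\end{thm}

\begin{proof}
Since $\#\Delta\le\#Q_{n+1}$, Theorem \ref{thm:main} settles any finite set of
dimensions. We may therefore assume that $d$ is large. Suppose that equality holds,
and put
$$
 a=2^{-14}\frac{n^2}{d+n},\qquad R=n+\lfloor a\rfloor\le2n,\qquad
 h=\max\left\{1,\left\lfloor\frac R{2d}\right\rfloor\right\}.
$$

We first estimate the mean of $\tau(k)=\sum_i\min\{|k_i|,h\}$ over $Q_R$. The number
of points of $Q_R$ with exactly $s$ nonzero coordinates is $2^s\binom ds\binom Rs$.
With $\mu=\min\{d,R\}$, this number at least doubles from $s$ to $s+1$ as long as
$2s+1\le\mu$. Hence at least half of the points have $s\ge\mu/2$, and the mean of $s$
is at least $\mu/4$. Among the points with a given support, the proportion for which
a given nonzero coordinate has modulus at least $h$ is
$\binom{R-h+1}s/\binom Rs\ge1-s(h-1)/R\ge\frac12$. Thus the mean of $\tau$ is at least
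$\mu h/8\ge R/32$. As $\tau\le R$, the set $S=\{k\in Q_R:\tau(k)\ge R/64\}$ has at
least $\#Q_R/64$ elements.

Let $u_k$ be the vector indexed by $(i,\pm,j)$, $1\le i\le d$, $j\ge1$, whose entry is
$1$ if $\pm k_i\ge j$ and $0$ otherwise. Then $\|u_k-u_l\|_2^2=|k-l|$. Let $z$ have the
entry $\zeta=R/(128dh)$ if $j\le h$ and $0$ otherwise. Since $dh\le d+R$, we have for
$k\in S$
$$
 \|u_k-z\|_2^2=|k|-2\zeta\tau(k)+2dh\zeta^2\le R-2^{-13}\frac{R^2}{d+R}\le n-a .
$$
It follows that $\la u_k-z,u_l-z\ra\le-a$ whenever $k,l\in S$ and $|k-l|>m$. By
Lemma \ref{lem:psi}(1),
$$
 0\le\sum_{k,l\in S}\psi(k-l)\la u_k-z,u_l-z\ra
 \le n\,\#S-a\sum_{k,l\in S}\psi(k-l)\le n\,\#S-\frac{a(\#S)^2}N .
$$
Since $N\le\#Q_{n+1}$, we conclude that
\begin{equation}\label{elias}
 \frac{\#Q_R}{\#Q_{n+1}}\le\frac{64n}a=2^{20}\left(1+\frac dn\right).
\end{equation}
For large $C$ and $d$ we have $a\ge4$, and the left hand side is the product of the
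ratios $\#Q_{j+1}/\#Q_j$ for $n<j<R$. There are at least $a-2$ of them.

\medskip\noindent
{\it Case 1.} $n\ge d^{2/3}$. We have $\binom{j+1}s\ge(1+\frac s{j+1})\binom js$, and
the mean of $s$ over $Q_j$ is at least $\min\{d,j\}/4$. Each ratio is therefore at
least $1+\min\{d,n\}/(8n)$. Since $a\min\{d,n\}/n\ge2^{-15}d^{1/3}$, the left hand
side of \eqref{elias} is at least $\exp(cd^{1/3})$ with an absolute $c>0$. The right
hand side is $O(d^{1/3})$, a contradiction for large $d$.

\medskip\noindent
{\it Case 2.} $n<d^{2/3}$. Changing a zero coordinate of a point of $Q_j$ to $\pm1$
gives a point of $Q_{j+1}$, and each point arises in at most $j+1$ ways. Each ratio is
therefore at least $2(d-j)/(j+1)\ge d/(2n)$, and \eqref{elias} gives
$(d/2n)^2\le2^{20}(1+d/n)$. This is false for large $d$, because $d/n>d^{1/3}$.
\end{proof}

In three dimensions, Lemma \ref{lem:psi}(2) leads to an explicit result. Counting
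points by types, as we do below, is familiar from the theory of Lee codes; compare
\cite{P}.

\begin{thm}
If $d=3$, then the inequality \eqref{moller} is strict for every $m\ge6$.
\end{thm}

\begin{proof}
Suppose that equality holds. For a function $f$ on $\{q:|q|=r\}$,
Lemma \ref{lem:psi}(2) gives
\begin{equation}\label{count}
 \sum_{|q|=r}f(q)=\sum_{|y|=m+1}\psi(y)\sum_{|q|=r,\ q\prec y}f(q).
\end{equation}
Our functions $f$ will be invariant under signed permutations, so in evaluating the
inner sum we may assume that $y_1\ge y_2\ge y_3\ge0$.

\medskip\noindent
{\it Case 1.} $m\ge8$, so that $n\ge4$. Let $\nu_j(y)$ be the inner sum for
$f(q)=\#\{i:|q_i|=j\}$. The left hand side of \eqref{count} is $12r$ for $j=0$ and
$24(r-1)$ for $j=1$. To reach a contradiction it suffices to show that
\begin{equation}\label{nu}
 \nu_1(y)-\nu_0(y)<(1-2/r)\,\nu_0(y)\qquad\hbox{whenever $|y|=m+1$}.
\end{equation}
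Let $b_i(k)$ be the number of ways to write $k$ as an ordered sum of two nonnegative
integers, bounded respectively by the two coordinates of $y$ other than $y_i$. Since
$|y-q|=n$,
$$
 \nu_0(y)=\sum_ib_i(n-y_i),\qquad \nu_1(y)\le\sum_ib_i(n-y_i+1).
$$
As $b_i(k+1)\le b_i(k)+1$, we always have $\nu_1-\nu_0\le3$.

If $y_1\le n+1$, then any two coordinates add up to at least $n$, so that
$b_i(n-y_i)=n-y_i+1$ and $\nu_0=3n+2-m$. The right hand side of \eqref{nu} is then
$(n-1)(n+2)/(n+1)$ for even $m$ and $n(n+1)/(n+2)$ for odd $m$, and both exceed $3$.
If $y_1\ge n+2$, then $y_2+y_3\le n$. The terms with $i=1$ vanish, both terms with
$i=2$ equal $y_3+1$, and both terms with $i=3$ equal $y_2+1$. Hence $\nu_1\le\nu_0$
and $\nu_0>0$, and \eqref{nu} holds again.

For the two remaining degrees, let $t_\alpha=t_\alpha(y)$ be the number of $q\prec y$
for which the nonzero $|q_i|$ form the partition $\alpha$ of $r$.

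\medskip\noindent
{\it Case 2.} $m=6$ and $r=4$. We claim that $6t_{211}\le2t_4+3t_{31}+4t_{22}$. The
left hand side is zero if $y_3=0$, and the other $y$ are as follows:
$$
\begin{array}{c|cccc}
 y&t_4&t_{31}&t_{22}&t_{211}\\ \hline
 (5,1,1)&1&2&0&1\\
 (4,2,1)&1&2&1&2\\
 (3,3,1)&0&4&1&2\\
 (3,2,2)&0&2&3&3
\end{array}
$$
In $\ZZ^3$ these four types have $6$, $24$, $12$ and $24$ points. Thus \eqref{count}
gives $144\le132$, a contradiction.

\medskip\noindent
{\it Case 3.} $m=7$ and $r=5$. Now $8t_{311}+4t_{221}\le4t_{41}+7t_{32}$. This is
again trivial if $y_3=0$, and otherwise it follows from the table
$$
\begin{array}{c|cccc}
 y&t_{41}&t_{32}&t_{311}&t_{221}\\ \hline
 (6,1,1)&2&0&1&0\\
 (5,2,1)&2&1&1&1\\
 (4,3,1)&2&2&2&1\\
 (4,2,2)&2&2&1&3\\
 (3,3,2)&0&4&2&3
\end{array}
$$
Each of these four types has $24$ points in $\ZZ^3$. Thus \eqref{count} gives
$288\le264$, a contradiction.
\end{proof}

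\begin{rem}
The range $m\ge6$ cannot be extended to $m=5$, where a lattice rule with $38$ nodes
attains \eqref{moller}; see \cite{CL}. Since the bound is also attained for $m\le3$,
the only degree that we leave undecided in three dimensions is $m=4$.
\end{rem}

\end{document}
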